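# The helimagnet/ferromagnet transition of a two-dimensional frustrated spin system at positive temperature: emergence of chirality and algebraic order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the translation-invariant Gibbs states of the planar $J_1$-$J_3$ model on $\mathbb Z^2$ at low temperature $T$, for $J_1/J_3=4(1-\delta)$ near the transition value $4$. The result holds outside a window of width $O(T)$ around the curve $\delta=\frac{3\sqrt2}{16\pi}T\log\frac1T$. On one side of the window there are exactly four ergodic states, which are chiral and have algebraic helical order. On the other side there is exactly one, and it has algebraic ferromagnetic order. In both cases we obtain the exact asymptotics of the spin correlation.

## 1. Introduction

Competing exchange interactions can make the spins of a planar magnet wind into a helix. A helix has a handedness, so a discrete order parameter, the chirality, then coexists with the continuous rotation symmetry. A basic example is the $J_1$-$J_3$ model. For $u\colon\mathbb Z^2\to\mathbb S^1$ its energy is
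$$E(u)=-J_1\sum_{x,i}u_x\cdot u_{x+e_i}+J_3\sum_{x,i}u_x\cdot u_{x+2e_i},\qquad J_3=1,\quad J_1=4(1-\delta).\tag{1.1}$$
For $\delta\le0$ the ground states are constant. For $0<\delta<1$ they are the helices $e^{i(\theta_0+q\sigma\cdot x)}$ with $\cos q=1-\delta$, which come in four chiralities $\sigma\in\{\pm1\}^2$.

The neighborhood of $\delta=0$ is well understood at zero temperature. Cicalese and Solombrino [8] computed the cost of a chirality transition in a spin chain. Cicalese, Forster and Orlando [6] found the $\Gamma$-limit of (1.1) and showed that a curl-free constraint makes chirality walls rigid; see [7] for the $J_1$-$J_2$-$J_3$ model. Here we ask what happens at temperature $T>0$: where the transition takes place, and which phases it separates.

For helimagnets these questions have been studied by simulations and by physical arguments [19, 20]. Rigorous results on algebraic order go back to Fröhlich and Spencer [11]. They now include precise correlation asymptotics for the Villain model [18], based on the renormalization group of [3], and the critical exponent of the $XY$ model [17]. These works concern ferromagnets, which have a dual height function with positive weights. No such representation is known for (1.1). The Pirogov–Sinai theory for continuous spins [10] requires massive phases. The theory of non-convex gradient models [1, 5] allows neither vortices nor coexisting ground states, and it needs a non-degenerate spin-wave stiffness. In our problem the stiffness vanishes at $\delta=0$.

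Let us explain heuristically where the transition should be. For a slowly varying field $u=e^{i\theta}$ one has, as in [6],
$$E(u)-\min E\simeq\frac12\sum_{i=1}^2\int(\partial_{ii}\theta)^2+\big((\partial_i\theta)^2-2\delta\big)^2\,dx .$$
A wall has width $\delta^{-1/2}$, and the smallest droplet of a different chirality costs an energy of order $\delta$. This suggests a transition at $T\sim\delta$, which is wrong by a logarithm. Spin waves shorter than the wall width give $\partial_i\theta$ the variance
$$\frac T{4\pi^2}\int_{\sqrt\delta<|\mathbf k|<1}\frac{\mathbf k_1^2}{\mathbf k_1^4+\mathbf k_2^4}\,d\mathbf k\simeq\frac{\sqrt2}{8\pi}\,T\log\frac1\delta .$$
Averaging the quartic term over these waves lowers $\delta$ by $\frac32$ times this variance. The relevant parameter should therefore be
$$\Theta:=\frac\delta T-c_0\log\frac1T,\qquad c_0:=\frac{3\sqrt2}{16\pi}.\tag{1.2}$$
A similar shift occurs for Ising models with Kac potentials [16]. Theorem 2.1 confirms this prediction and describes the phases whenever $|\Theta|$ exceeds a fixed constant.

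The proof has two parts. On the scale of a wall we expand around Gaussian measures indexed by the chirality, in the spirit of Glimm, Jaffe and Spencer [13]. Short waves are controlled by pathwise bounds like those of Barashkov and Gubinelli [2]. Walls are controlled by a quantitative form of the rigidity discovered in [6].

On larger scales the Gaussian measures are massless, and we renormalize. We let the hard cores of the defects grow, an idea of Kosterlitz [14], and we tune the Gaussian measures as in [1, 5]. The main new tool is a norm built on Talagrand's transportation inequality. It is exactly submultiplicative, and it treats large fields, vortices and walls together, uniformly in the wall width.

## 2. The model and main result

### 2.1. Basic notation

We regard $\mathbb S^1$ as a subset of $\mathbb C$ and write $u_x=e^{i\theta_x}$. The letters $C,c$ denote positive absolute constants, and further dependences are shown by subscripts. For a vector-valued lattice function we put $|y|_X^2=\sum_{x\in X}|y_x|^2$.

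### 2.2. Discrete functions

An *edge field* $w$ assigns a real number to each edge $(x,x+e_i)$. An example is the discrete gradient $\nabla\phi$. If $w^+$ and $w^-$ are the values on $(x,x+e_i)$ and $(x-e_i,x)$, we set
$$w_{x,i}=(a_i,d_i):=\big(\tfrac12(w^++w^-),\,w^+-w^-\big),\qquad a_x(w)=(a_1,a_2),\qquad d_x(w)=(d_1,d_2).$$
The curl of $w$ is its circulation around a plaquette.

### 2.3. Assumptions on the model

The energy (1.1) equals $\sum_{x,i}W_\delta((\nabla\theta)_{x,i})$, where
$$W_\delta(a,d)=\cos2a-4(1-\delta)\cos a\cos\tfrac d2 .$$
Gibbs measures are the solutions of the DLR equations for the weight $e^{-E/T}$ and the uniform measure on $\mathbb S^1$. We assume that $|\delta|\le\frac14$, and we define $\Theta$ by (1.2).

### 2.4. The main result

**Theorem 2.1.** *There exist $T_0,K,\kappa>0$ such that the following holds for $0<T\le T_0$ and $|\delta|\le\frac14$.*

*i) (Ferromagnetic phase) If $\Theta\le-K$, there is exactly one translation-invariant Gibbs measure $\mu$. There are $Z,\eta>0$ such that, as $|x|\to\infty$,*
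$$\mu(u_x\bar u_0)=Z|x|^{-\eta}\big(1+O(|x|^{-\kappa})\big).$$

*ii) (Helimagnetic phase) If $\Theta\ge K$, the translation-invariant Gibbs measures are the convex combinations of four distinct ergodic measures $\mu_\sigma$, $\sigma\in\{\pm1\}^2$. There are $Z,\eta,p>0$ and $\varrho\in(-1,1)$ such that, as $|x|\to\infty$,*
$$\mu_\sigma(u_x\bar u_0)=Z\,e^{ip\,\sigma\cdot x}\big(|x|^2+\varrho\,\sigma_1\sigma_2x_1x_2\big)^{-\eta/2}\big(1+O(|x|^{-\kappa})\big).$$

*iii) (Asymptotics) Let $T,\delta\to0$ and $|\Theta|\to\infty$. In case i), $\eta\sim1/(8\pi|\Theta|)$. In case ii), $\eta\sim1/(16\pi\Theta)$, $p\sim\sqrt{2T\Theta}$, and $\varrho\to0$.*

The constants in the error terms of i) and ii) may depend on $T$ and $\delta$.

*Remark 2.2.* For small $\delta>0$, heating turns the helimagnet into a ferromagnet at
$$T\sim\frac{8\sqrt2\,\pi}{3}\,\frac{\delta}{\log(1/\delta)} .$$
At $J_1=4J_3$ the stiffness is created entirely by thermal fluctuations, and $\eta\sim\sqrt2/(3\log\frac1T)$. We make no claim about the window $|\Theta|<K$, where further phases may occur.

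## 3. Preliminary results on Gaussian gradient fields

### 3.1. Renormalized parameters

Let $T\le|\delta_*|\le\frac12$ and $T_*\in[T,2T]$, and put $W=W_{\delta_*}-\min W_{\delta_*}$. The wells of $W$ are $(\pm q,0)$, with Hessian $\mathrm{diag}(H_a,H_d)$. These quantities and the set $\Sigma$ of chiralities are as follows:

- if $\delta_*>0$, then $q=\arccos(1-\delta_*)$, $H_a=4\sin^2q$, $H_d=\cos^2q$, and $\Sigma=\{\pm1\}^2$;
- if $\delta_*<0$, then $q=0$, $H_a=4|\delta_*|$, $H_d=1-\delta_*$, and $\Sigma=\{(0,0)\}$.

We set
$$g=H_a/T_*,\qquad \xi=\sqrt{H_d/H_a}\asymp|\delta_*|^{-1/2},\qquad D\phi(x)=\big(a_x(\nabla\phi),\,\xi\,d_x(\nabla\phi)\big).$$
Up to a constant, $W=2(\cos a-1+\delta_*)^2+4(1-\delta_*)\cos a\,(1-\cos\frac d2)$. Let $\mathsf r$ be the distance of $(a,d)$ from the wells. This formula near the wells, and compactness away from them, give
$$W(a,d)\ge c\,(d^2+\xi^{-2}\mathsf r^2+\mathsf r^4)\tag{3.1}$$
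on a fixed neighborhood of $\{|a|+|d|/2\le\pi\}$.

Let $\Xi=\nabla\phi/\sqrt g$, where $\nabla\phi$ is the stationary Gaussian field on $\mathbb Z^2$ with formal density $e^{-|D\phi|^2/2}$. The two components of $\Xi_{x,i}$ are independent. Their variances are $T_*\Gamma_a$ and $T_*\Gamma_d$, where $\Gamma_a,\Gamma_d$ are continuous functions of $\delta_*$. The Wick ordering of an entire function $f$ is ${:}f{:}(v)=\mathbb Ef(v+i\,\Xi_{0,1})$.

**Lemma 3.1.** *Let $T$ be small and $|\Theta|$ large. One can choose $\delta_*,T_*$ so that $T^{-1}W_\delta=T_*^{-1}{:}W{:}+\mathrm{const}$. Moreover, $\delta_*/T\sim\Theta$ as $|\Theta|\to\infty$, and $T_*\sim T$ as $T\to0$.*

*Proof.* We have $\Gamma_d=O(1)$. Since $H_d=1+O(\delta_*)$ and $\int_0^{2\pi}\cos^2/(\cos^4+\sin^4)=\sqrt2\,\pi$, polar coordinates give
$$\Gamma_a=\int_{[-\pi,\pi]^2}\frac{\sin^2\mathbf k_1}{\sum_i\big(H_a\sin^2\mathbf k_i+16H_d\sin^4(\mathbf k_i/2)\big)}\frac{d\mathbf k}{4\pi^2}=\frac{\sqrt2}{8\pi}\log\frac1{|\delta_*|}+O(1).$$
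The required identity is equivalent to
$$T=T_*e^{-2T_*\Gamma_a},\qquad1-\delta=(1-\delta_*)\,e^{-T_*(\frac32\Gamma_a-\frac18\Gamma_d)}.$$
Given $\delta_*$, the first equation has a unique solution $T_*\in[T,2T]$, which is continuous in $\delta_*$. Since $|\delta_*|\Gamma_a+T\Gamma_a^2\le C$, the second equation then defines a value $\delta=\delta_*+\frac32T\Gamma_a+O(T)$. For this value,
$$\Theta=\frac{\delta_*}T-c_0\log\frac{|\delta_*|}T+O(1).$$
At $\delta_*=\pm T$ we get $|\Theta|\le C$, and at $\delta_*=\pm\frac12$ we get $\pm\delta>\frac14$. The intermediate value theorem concludes the proof. ∎

We fix these parameters. By enlarging $K$ we may take $g$ as large as we wish. Our small parameter is
$$\varepsilon:=g^{-1/24}.$$

### 3.2. The reference measure

Fix an integer $\ell\equiv1\pmod6$ with $\xi+100\le\ell\le\xi+106$. *Blocks* are the translates by $\ell\mathbb Z^2$ of the $\ell\times\ell$ square centered at the origin. We work on a torus $\Lambda$ of $n\times n$ blocks, with $n\ge n_0(T,\delta)$.

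Distances between blocks are measured in the maximum norm, in units of $\ell$. For a set $X$ of blocks, $\#X$ is its cardinality and $X^r$ is its $r$-neighborhood. We write $B_r=\{0\}^r$, and we identify a set of blocks with the set of its sites.

Let $\mathcal G$ be the finite group generated by the symmetries of the square and by $\theta\mapsto-\theta$. It acts transitively on $\Sigma$. Let $\mathcal P$ be the space of $\mathcal G$-covariant families of real polynomials
$$P_\alpha(v)=P^0+P^1_\alpha\cdot v+\tfrac12v\cdot P^2_\alpha v,\qquad\alpha\in\Sigma,\ v\in\mathbb R^2 .$$
Thus $P_\alpha^1$ is a multiple of $\alpha$, and $P_\alpha^2$ is a combination of $I$ and $\alpha\otimes\alpha$. We use the norms $|P|_r=|P^0|+|P_\alpha^1|/r+|P_\alpha^2|/r^2$.

Our reference measure depends on a parameter $t\in\mathcal P$ with $|t|_1\le\varepsilon^2$, which will be chosen in Section 6. All estimates are uniform in $t$. We put
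$$p_\alpha=q\alpha-\frac{t^1_\alpha}{\ell\sqrt g},\qquad A_\alpha=I+t_\alpha^2,\qquad\eta=\frac1{2\pi g\sqrt{\det A_\alpha}}.\tag{3.2}$$

A *configuration* $\omega=(\theta,w,\sigma)$ consists of angles $\theta_x\in\mathbb R/2\pi\mathbb Z$, an edge field $w\equiv\nabla\theta\pmod{2\pi}$, and a chirality $\sigma_b\in\Sigma$ for every block $b$. We write $\sigma(x)=\sigma_b$ for $x\in b$. A *vortex* is a plaquette where $\operatorname{curl}w\ne0$. Define
$$y_x=(y_x',y_x'')=\sqrt g\,\big(a_x(w)-p_{\sigma(x)},\ \xi d_x(w)\big),\qquad\mathcal Q_\sigma(y)=\sum_x\big(y'_x\cdot A_{\sigma(x)}y_x'+|y_x''|^2\big).$$
The reference measure is $d\gamma=e^{-\mathcal Q_\sigma(y)/2}d\omega$, where $d\omega$ is Lebesgue measure in $\theta$ times counting measure in $(w,\sigma)$. We denote by $y^\circ$ the value of $y$ for $t=0$.

Let $\mathcal C_\alpha$ be the covariance of $a_0(\nabla\phi)$ for the stationary Gaussian field with energy $\frac12\mathcal Q_\alpha(D\phi)$. For $P\in\mathcal P$ and $\sigma_b=\alpha$ we set
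$$P[y]_b=\ell^{-2}\sum_{x\in b}P_\alpha(\ell y'_x)-\tfrac12\ell^2\operatorname{tr}(P^2_\alpha\mathcal C_\alpha),\qquad I_b=\frac1{T_*}\sum_{x\in b,\,i}{:}\widetilde W_{\alpha_i}{:}(w_{x,i}).$$
Here $\widetilde W_{\alpha_i}$ is $W$ minus its second-order Taylor polynomial at $(q\alpha_i,0)$.

A block $b$ is *admissible* if $|w|\le\pi$ on all edges touching it and, when $\delta_*>0$, the vector $\sum_{x\in b}a_x(w)$ has the signs $\sigma_b$. We define
$$\rho_b=\mathbf 1_{\{b\text{ admissible}\}}\,e^{t[y]_b-I_b}.$$
The contribution of $b$ to $\frac12\mathcal Q_\sigma(y)-\frac12|y^\circ|^2$ is $t[y]_b$ plus a constant independent of $\sigma_b$. By Lemma 3.1, *the Gibbs measure $\mu_n$ on $\Lambda$ is the normalized $\theta$-marginal of $\prod_b\rho_b\,d\gamma$, for every $t$.*

A block $b$ is *flat* if $\sigma$ is constant on $\{b\}^1$ and no vortex has a vertex in $b$. We denote the indicator of this event by $\chi_b$ and put $f_b=\rho_b-\chi_b$. The symbols $\rho_X,\chi_X,f_X$ denote products over $b\in X$.

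### 3.3. Elliptic estimates

Fix $\alpha\in\Sigma$. Let $\mathcal L$ be the operator associated with $\mathcal Q_\alpha(D\phi)$, and let
$$\mathfrak a_\alpha(x)=\int_{[-\pi,\pi]^2}\frac{1-\cos\mathbf k\cdot x}{\widehat{\mathcal L}(\mathbf k)}\,\frac{d\mathbf k}{4\pi^2}$$
be its potential kernel. A function $h$ is *harmonic* in $V$ if $\mathcal Lh=0$ there. The *Dirichlet field* of $V$ is the Gaussian field $\psi$ that vanishes outside $V$ and has density proportional to $e^{-\mathcal Q_\alpha(D\psi)/2}$. The following facts are proved in the Appendix.

**Lemma 3.2.** *a) Let $\varphi$ be a cut-off function that is smooth on a scale $\mathsf s\ge\ell$. Assume that it varies only inside a square or square annulus $S$ whose size and width are comparable to $\mathsf s$. If $\bar\phi$ is the mean of $\phi$ on $S$, then $|D(\varphi(\phi-\bar\phi))-\varphi D\phi|\le C|D\phi|_S$.*

*b) Let $h$ be harmonic in a square $S$ of side $\mathsf s\ge\ell$. For $j\ge1$ we have $|\nabla^jh|\le C_j\mathsf s^{-j}|Dh|_S$ on the concentric square of side $2\mathsf s/3$. Hence, if $h$ is random and centered and $Dh|_S$ has covariance at most $CI$, then $\mathbb E|\nabla^jh(x)|^2\le C_j\mathsf s^{-2j}$ there.*

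*c) We have $\mathfrak a_\alpha(x)=g\eta\log(|A_\alpha^{-1/2}x|/\ell)+\mathrm{const}+O(\ell/|x|)$. The Dirichlet field of $B_r$, $r\ge1$, satisfies $\mathbb E\psi(x_0)^2=g\eta\log r+O(1)$ for $x_0\in B_0$. If $\sum m_j=0$, the variance of $\sum m_j\psi(x_j)$ tends to $-\sum_{i,j}m_im_j\mathfrak a_\alpha(x_i-x_j)$ as $r\to\infty$.*

*d) All covariances between $\Xi_{x,i}$ and $\Xi_{x',i'}$ are bounded by $CT_*\log\big(2+\ell/(1+|x-x'|)\big)$.*

### 3.4. Gaussian fields with chirality walls

Let $\Pi$ be the orthogonal projection of $(\mathbb R^4)^\Lambda$ onto the range of $D$, and let $\mathsf n$ be white noise. Set $M_\alpha y=(t_\alpha^2y',0)$ and
$$\zeta=\Pi\mathsf n,\qquad\zeta^\alpha=(1+\Pi M_\alpha\Pi)^{-1/2}\Pi\mathsf n,\qquad\zeta^\sigma_x=\zeta_x^{\sigma(x)}.$$
Thus $\zeta^\alpha$ is the Gaussian gradient field of the pure chirality $\alpha$, and $\zeta^\sigma$ is a patchwork of such fields. The next lemma compares the patchwork with the actual Gaussian field of $\mathcal Q_\sigma$.

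Write $\mathcal Z_\sigma(V)=\int e^{-\mathcal Q_\sigma(D\psi)/2}d\psi$, the integral being over functions supported in $V$, and modulo constants if $V=\Lambda$. Let $\psi_\sigma$ be the corresponding Gaussian field.

**Lemma 3.3.** *Let $\mathsf w$ be the number of blocks that have a neighbor of different chirality. Assume either that $X=V=\Lambda$, or that $X=B_r$, $V\supset B_{8r}$ is a square, and $\sigma=\alpha$ outside $B_{r-1}$. For a suitable coupling,*
$$\big|\log\big(\mathcal Z_\sigma(V)/\mathcal Z_\alpha(V)\big)\big|+\mathbb E|D\psi_\sigma-\zeta^\sigma|_X^2\le C(1+\mathsf w).$$

*Proof.* **Step 1:** The torus. Let $\mathsf K$ be the convolution operator $y\mapsto\Pi(y',0)$. Its symbol is $O((1+\ell|\mathbf k|)^{-1})$, and one derivative of the symbol costs a factor $|\mathbf k|^{-1}$. Its dyadic piece at $|\mathbf k|\asymp\nu$ therefore satisfies
$$\sum_x|x||\mathsf K_\nu(x)|^2\le\|\mathsf K_\nu\|_2\,\||x|\mathsf K_\nu\|_2\le C\nu(1+\ell\nu)^{-2}.$$
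Summing the square roots gives $\sum|x||\mathsf K(x)|^2\le C/\ell$. At most $C|x|\ell\mathsf w$ sites $x'$ satisfy $\sigma(x')\ne\sigma(x'+x)$. If $1_\alpha$ is the indicator of $\{\sigma=\alpha\}$, it follows that $\|[1_\alpha,\mathsf K]\|_{HS}^2\le C\mathsf w$.

Let $M_\sigma$ act as $M_{\sigma(x)}$ at the site $x$. Then
$$1_\alpha\big((\Pi M_\sigma)^j-(\Pi M_\alpha)^j\big)=\sum_{i<j}1_\alpha(\Pi M_\alpha)^i\Pi(M_\sigma-M_\alpha)\,(1-1_\alpha)\,(\Pi M_\sigma)^{j-i-1}.$$
Commuting $1_\alpha$ up to the factor $1-1_\alpha$ bounds the Hilbert–Schmidt norm by $j^2(C\varepsilon)^j\sqrt{\mathsf w}$. In the trace we can do this from both sides, which gives the bound $j^3(C\varepsilon)^j\mathsf w$.

Now realize $D\psi_\sigma$ as $(1+\Pi M_\sigma\Pi)^{-1/2}\Pi\mathsf n$, and expand both this expression and $\log\det(1+\Pi M_\sigma\Pi)$ in power series. The two claims follow, because by symmetry $\operatorname{Tr}\big(1_\alpha\log(1+\Pi M_\alpha)\big)$ is the volume of $\{\sigma=\alpha\}$ times a number independent of $\alpha$.

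**Step 2:** The square. The field on the torus is an independent sum $\psi_\sigma+h$, where $h$ minimizes $\mathcal Q_\sigma(Dh)$ under variations in $V$. Let $S=B_{5r}\setminus B_{2r}$, and let $\varphi$ be a cut-off between $B_{3r}$ and $B_{4r}$. Comparison with $h-\varphi(h-\bar h)$ and Lemma 3.2 a) give $|Dh|_{B_{2r}}\le C|Dh|_S$. Near $S$ the coefficients are constant, so Lemma 3.2 b) yields $\mathbb E|Dh|^2_{B_{2r}}\le C$. Together with Step 1, this proves the coupling estimate.

The same bound on $h$ holds along the segment from $M_\alpha$ to $M_\sigma$. Along that segment the derivative of $\log(\mathcal Z(\Lambda)/\mathcal Z(V))$ is $-\frac12\mathbb E\langle Dh,(M_\sigma-M_\alpha)Dh\rangle=O(1)$. This proves the other estimate. ∎

## 4. Proof of the estimates on the scale of a wall

We first introduce the norm. It contains two absolute constants. The constant $\vartheta\in(0,1)$ is fixed in Proposition 4.4, and $\tau>0$ is fixed afterwards, in Lemma 5.1.

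An *insertion* on a set $X$ of blocks is a measurable function of $\theta$ and $\sigma$ on $X^1$ and of $w$ on the edges touching $X^1$. It is regarded as an insertion on any $X'\supset X$ by multiplying it by $\chi_{X'\setminus X}$. In particular, $P\in\mathcal P$ denotes the insertion $P[y]_0\chi_0$.

The *label* $s$ of a configuration on $X$ consists of $\sigma$ on $X^1$ and of $\operatorname{curl}w$ on the plaquettes with a vertex in $X$. We write $|s|$ for the number of non-flat blocks of $X$.

A *$V$-fiber* is obtained by fixing $\theta$ and $\sigma$ outside $V$, and $w$ on the edges not touching $V$.

**Definition 4.1.** If $F$ is supported on a single label $s$, we set
$$\mathfrak s_X(F)=e^{\tau|s|}\exp\mathbb E\sup_\omega\Big[\log|F(\omega)|-\frac\vartheta2|y-\zeta^\sigma|_X^2\Big].$$
For general $F$, we let $|||F|||_X$ be the infimum of $\sum_j\mathfrak s_X(F_j)$ over countable families of single-label insertions with $|F|\le\sum_j|F_j|$.

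Consider the insertions $F$ with $|||F|||_X<\infty$ such that, for some $V$ with $V^2\subset X$, the integral of $Fe^{-\mathcal Q_\sigma/2}$ over every $V$-fiber converges absolutely and vanishes. Their linear combinations are called *null*. Finally,
$$\|F\|_X=\inf\{|||F-F_0|||_X:\ F_0\text{ null}\}.$$

This is a seminorm, and it satisfies
$$\|FF'\|_{X\cup X'}\le\|F\|_X\|F'\|_{X'}\ \text{ if }X\cap X'=\emptyset,\qquad\|F\|_{X'}\le\|F\|_X\ \text{ if }X\subset X'.\tag{4.1}$$
The second inequality requires that each component of $X'$ meet $X$, so that the label on $X$ determines the label on $X'$. Each further component costs a factor at most $4$. To verify (4.1), note that the supremum of a sum is at most the sum of the suprema. Moreover, null insertions remain null, because an insertion on a set disjoint from $X$ is constant on the fibers in question.

In this section $\Xi$ denotes the field on the torus with $\sqrt g\,(a(\Xi),\xi d(\Xi))=\zeta$. Its local moments converge to those on $\mathbb Z^2$, so we may use the latter for $n\ge n_0$. Given a configuration, we put
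$$v=w-\Xi,\qquad z=y^\circ-\zeta,\qquad\mathcal E_b=|z|_b^2+\frac1{T_*}\sum_{x\in b,\,i}|v_{x,i}-(q\sigma_{b,i},0)|^4.$$
The next lemma shows that Wick ordering cancels the effect of the short waves.

**Lemma 4.2.** *There are random variables $R_b\ge1$ with $\mathbb ER_b\le C$ such that, for all configurations and all $P\in\mathcal P$,*
$$\Big|I_b-\frac1{T_*}\sum_{x\in b,\,i}\widetilde W_{\sigma_{b,i}}(v_{x,i})\Big|\le C\varepsilon^3(R_b+\mathcal E_b),\qquad|P[y]_b|\le C|P|_1(R_b+|z|_b^2).$$
*Moreover, $R_b$ dominates $T_*^{-1}\sum_{x\in b,i}|\Xi_{x,i}|^5$, $|\ell^{-1}\sum_b\zeta'_x|^2$, and $|\zeta^\alpha-\zeta|^2_b$ for all $\alpha$.*

*Proof.* **Step 1:** A bound along lines. Let $\mathsf f$ be a Wick monomial of degree between $1$ and $4$ in the components of $T_*^{-1/2}\Xi$ at a site. For a row or a column of $b$, put $\mathsf f^*=\max_J(\ell|J|)^{-1/2}|\sum_J\mathsf f|$, where $J$ ranges over its intervals.

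By Lemma 3.2 d) and the equivalence of moments of Gaussian polynomials,
$$\Big\|\sum_J\mathsf f\Big\|_{L^8}\le C|J|\log^2(2\ell/|J|)\le C|J|^{3/4}\ell^{1/4}.$$
Every interval is a union of dyadic intervals, at most two of each length. Summing eighth moments over the dyadic intervals thus gives $\mathbb E(\mathsf f^*)^8\le C$.

Let $\langle\cdot\rangle$ denote the average on the line, and let $G$ be any function on it. Cut the line into $j\le\ell$ intervals of comparable lengths and sum by parts on each. This gives $|\langle\mathsf fG\rangle|\le C\mathsf f^*j^{-1/2}(j\langle|G|\rangle+\langle\ell|\nabla G|\rangle)$. Optimizing in $j$, we find
$$|\langle\mathsf fG\rangle|\le C\mathsf f^*\langle|G|\rangle^{1/2}\langle|G|+\ell|\nabla G|\rangle^{1/2}.\tag{4.2}$$

**Step 2:** Expansion of $I_b$. Fix a direction $i$, and put $\lambda=T_*\ell^2\asymp1/g$. Introduce the rescaled variable $\mathsf v=(\mathsf a,\mathsf d)=T_*^{-1/2}(v_{x,i}-(q\sigma_{b,i},0))$, and let $\Psi(\mathsf v)=\ell^2T_*^{-1}\widetilde W_{\sigma_{b,i}}(v_{x,i})$. Since $W$ is even and $q\le C/\ell$,
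$$|\nabla^j\Psi|\le C(\lambda^{1/2}+\lambda|\mathsf v|)|\mathsf v|^{3-j}\quad(j\le3),\qquad|\nabla^j\Psi|\le C\lambda T_*^{(j-4)/2}\quad(j=4,5).\tag{4.3}$$
We apply Taylor's formula at $\mathsf v$ in the definition of Wick ordering. The terms of order $1\le j\le4$ have the form $\mathsf fG$ with $G=\partial^j\Psi(\mathsf v)$. The remainder is at most $C\lambda T_*^{1/2}(|T_*^{-1/2}\Xi_{x,i}|^5+\log^{5/2}\ell)$. Its mean is $O(\lambda)$, because $T_*\le\ell^{-2}$.

Set $\mathsf e=1+|\mathsf v|^2+\lambda|\mathsf v|^4+\ell^2\mathsf d^2$. By (4.3), $|G|\le C\lambda^{1/4}\mathsf e^{3/4}$. The increment of $\mathsf v$ in the direction $i$ is at most $C(|\mathsf d_x|+|\mathsf d_{x+e_i}|)$, so that $\ell|G_{x+e_i}-G_x|\le C(\mathsf e_x+\mathsf e_{x+e_i})$. On each line in the direction $i$, (4.2) gives
$$|\langle\mathsf fG\rangle|\le C\lambda^{1/8}\mathsf f^*\langle\mathsf e\rangle^{7/8}\le C\varepsilon^3\big((\mathsf f^*)^8+\langle\mathsf e\rangle\big).$$
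The block average of $\mathsf e$ is at most $C(1+\mathcal E_b)$. Averaging over the lines proves the first inequality.

**Step 3:** The remaining bounds. Insert $y'=\zeta'+z'+t_{\sigma_b}^1/\ell$ in $P[y]_b$. The products $\zeta_i'z'_j$ are estimated by (4.2) along the lines in the direction $j$. The terms involving only $\zeta'$ are Wick monomials, up to the change of the Wick constant from $t=0$ to $\ell^2\mathcal C_\alpha$. Both this change and $\mathbb E|\zeta^\alpha-\zeta|_b^2$ are bounded by $C\int\ell^2(1+\ell|\mathbf k|)^{-4}d\mathbf k\le C$.

The other two quantities in the statement have bounded means by Lemma 3.2 d). We take for $R_b$ the sum of $1$ and of all the random quantities that have appeared. ∎

The energy controls only the pure second derivatives of the angle. As in [6], the curl-free condition is what couples different rows.

**Lemma 4.3.** *If $v$ is curl-free on $S=\{b\}^1$, there is $\alpha\in\Sigma$ such that*
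$$\sum_S|a_x(v)-q\alpha|^2\le C\sum_S\big(\ell^2|d_x(v)|^2+\operatorname{dist}^2(a_x(v),q\Sigma)\big).$$

*Proof.* Write $v=\nabla\phi$ on $S$. Let $\pi_1$ and $\pi_2$ be the orthogonal projections onto the functions that are affine on each row and on each column, respectively. Then $\phi-\pi_1\pi_2\phi=(1-\pi_1)\phi+\pi_1(1-\pi_2)\phi$. One-dimensional Poincaré inequalities give
$$|\nabla_1(1-\pi_1)\phi|_S\le C\ell|d(v)|_S,\qquad|\nabla_1\pi_1(1-\pi_2)\phi|_S\le C\ell^{-1}|(1-\pi_2)\phi|_S\le C\ell|d(v)|_S.$$
Hence $a_1(v)$ is within $C\ell|d(v)|_S$ of $G=\nabla_1\pi_1\pi_2\phi$, which is an affine function of $x_2$.

The function $G$ has a constant sign $\alpha_1$ on an interval containing half of the rows. On that interval $|G-q\alpha_1|=\operatorname{dist}(G,\{\pm q\})$. The norm of an affine function on such an interval controls its norm on all of $S$. The second component is treated in the same way. ∎

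**Proposition 4.4.** *For a suitable $\vartheta<1$, every $\tau$, and all large $g$,*
$$|||f_Y|||_{Y^2}\le(C_\tau\varepsilon^2)^{\#Y},\qquad|||f_0-t|||_{B_2}\le C_\tau\varepsilon^3,\qquad|||P|||_{B_2}\le C|P|_1 .$$

*Proof.* Fix a label on $X=Y^2$. Call $b\in Y$ *quiet* if $\sigma$ is constant on $\{b\}^1$ and no vortex touches $\{b\}^1$. Let $n_1$ be the number of non-quiet blocks of $Y$, and let $n_2$ be the number of vortices.

**Step 1:** Stability. Let $Y_1\subset Y$ and $F=\rho_{Y_1}\chi_{X\setminus Y_1}$. We claim that, for an absolute constant $c_1\in(0,\frac12)$,
$$\log F\le(\tfrac12-c_1)|z|_X^2-c_1(gn_1+n_2/T_*)+C\sum_{b\in X}R_b.\tag{4.4}$$
We may assume $F>0$. For $b\in Y_1$, let $E_b$ be the sum over $x\in b$ and $i$ of $T_*^{-1}(d^2+\xi^{-2}\mathsf r^2+\mathsf r^4)$, evaluated at $v_{x,i}$. For the other blocks let $E_b=|z|_b^2$.

For $b\in Y_1$, admissibility and (3.1) give $T_*^{-1}\sum W(v_{x,i})\ge cE_b-CR_b$. Here the sites where $\Xi$ is not small are absorbed by $R_b$. We also have $\mathcal E_b\le C(|z|_b^2+E_b)$ and $T_*^{-1}\sum\widetilde W=T_*^{-1}\sum W-\frac12|z|_b^2$. Lemma 4.2 therefore yields
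$$\log F\le(\tfrac12+C\varepsilon^2)|z|_X^2-c\sum_XE_b+C\sum_XR_b .$$
It remains to prove that
$$|z|_X^2+gn_1+n_2/T_*\le C\sum_X(E_b+R_b).\tag{4.5}$$

All the vertices of a vortex lie in $Y_1$, and one of its edges carries $|w|\ge\pi/2$. Since $q\le\pi/3$, each vortex contributes at least $c/T_*\ge cg$ to $\sum(E_b+R_b)$. This bounds $n_2$.

Next fix $b\in Y$, and let $\mathsf S_b$ be the sum of $E_{b'}+R_{b'}$ over $b'\in\{b\}^2$. We always have $|z|_b^2\le CE_b+Cg$. If a vortex touches $\{b\}^1$, then $g\le C\mathsf S_b$. Otherwise, Lemma 4.3 provides $\alpha$ with $g\sum_{\{b\}^1}|a(v)-q\alpha|^2\le C\mathsf S_b$, and there are two cases.

- If $\sigma=\alpha$ on $\{b\}^1$, then $b$ is quiet and $|z|_b^2\le C\mathsf S_b$.
- If $\sigma_{b'}\ne\alpha$ for some $b'\in\{b\}^1$, then $g\le Cg\ell^2q^2\le C\mathsf S_b$. For $b'\in Y_1$ this follows from the sign condition in the definition of admissibility. For $b'\notin Y_1$ it follows from $E_{b'}=|z|_{b'}^2$.

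Summing over $b$ proves (4.5), and hence (4.4).

**Step 2:** Quiet blocks. If $b$ is quiet, then $v-q\sigma_b$ is a gradient on $\{b\}^1$. We cut off its potential using Lemma 3.2 a). For a compactly supported function, summation by parts bounds the $\ell^2$ norm of the mixed second derivative by those of the pure ones. The Sobolev inequality then gives $\ell^{-2}\sum_b|\mathsf v|^4\le C|z|_{\{b\}^1}^4$.

Put $\mathsf U_b=R_b+|z|^2_{\{b\}^1}$. By (4.3) and Lemma 4.2,
$$|I_b|\le C\varepsilon^3\mathsf U_b^2,\qquad|t[y]_b|\le C\varepsilon^2\mathsf U_b .$$
If $b$ is not admissible, then $cg\le\mathcal E_b+R_b\le C\mathsf U_b^2$. In all cases we obtain
$$|f_b|\le C\varepsilon^2\mathsf U_b^2(\rho_b+\chi_b),\qquad|f_b-t[y]_b|\le C\varepsilon^3\mathsf U_b^4(\rho_b+\chi_b).\tag{4.6}$$

**Step 3:** Conclusion. Use (4.6) on the quiet blocks and $|f_b|\le\rho_b+\chi_b$ on the others. Expand the product, and apply (4.4) to each of the $2^{\#Y}$ terms.

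Choose $\vartheta=1-c_1$. The remaining margin in the coefficient of $|z|^2_X$ absorbs the powers of $\mathsf U_b$. It also allows us to replace $z$ by $y-\zeta^\sigma$, at the cost $C\sum R_b$. The label thus contributes at most $(C_\tau\varepsilon^2)^{\#Y}e^{-c_1n_2/T_*}$.

There are at most $C^{\#Y}$ choices of $\sigma$. The sum over the vortices is at most $(1+4e^{-c_1/T_*})^{\ell^2\#Y}\le C^{\#Y}$. This proves the first inequality.

For the second, we use the second bound in (4.6) on quiet labels. On the other labels $\chi_0=0$, and (4.4) supplies a factor $e^{-c_1g}$. The third inequality follows from Lemma 4.2. ∎

## 5. Proof of the contraction estimates

Let $r\ge2$, let $L\ge20$ be a large integer, and assume $10Lr\le n$. The constants in this section do not depend on $L$ or $r$. Put $B=B_{Lr}$ and $V=B_{Lr-2}$, and fix a site $x_0\in B_0$.

A configuration that is flat on $B$ with chirality $\alpha$ has the form
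$$\theta=p_\alpha\cdot x+\phi/\sqrt g,\qquad y=D\phi\qquad\text{on }B,$$
where $\phi$ is unique up to a constant in $2\pi\sqrt g\,\mathbb Z$. The flat configurations in its $V$-fiber correspond to the functions $h+\psi$, where $h$ is the harmonic extension of $\phi$ into $V$ and $\psi$ is supported in $V$.

For an insertion $F$ on $B_r$, extended to $B$, let $\hat F_\alpha(h)$ be the integral of $Fe^{-\mathcal Q_\sigma/2}$ over this fiber, divided by the integral of $\chi_Be^{-\mathcal Q_\sigma/2}$. We use the seminorms
$$[h]=\max_{j=1,2}(\ell r)^j\sup_{B_{8r}}|\nabla^jh|,\qquad N(h)=\max_{j=1,2,3}(\ell Lr)^j\sup_{B_{Lr/2}}|\nabla^jh|,$$
which satisfy $[h]\le N(h)/L$.

We shall need the dual form of Talagrand's inequality [21, 4]. If $\mathsf x$ is a standard Gaussian vector in a Euclidean space and $G$ is measurable, then
$$\log\mathbb Ee^{G(\mathsf x)}\le\mathbb E\sup_z\big[G(\mathsf x+z)-\tfrac12|z|^2\big].\tag{5.1}$$

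**Lemma 5.1.** *For a sufficiently large absolute constant $\tau$ the following holds.*

*a) On $\{h(x_0)=0\}$, the function $\hat F_\alpha$ extends to an entire function with $|\hat F_\alpha(h)|\le C\|F\|_{B_r}e^{C[h]^2}$.*

*b) Every insertion on $\Lambda$ satisfies $|\int F\,d\gamma|\le C_g\|F\|_\Lambda\int\chi_\Lambda\,d\gamma$.*

*Proof.* We prove absolute bounds for insertions with a single label $s$. By Fubini's theorem, null insertions then contribute zero, and the lemma follows.

**Step 1:** Removal of neutral defects. In a), Stokes' formula shows that only labels with total vorticity zero and outer chirality $\alpha$ contribute. For such a label, $\operatorname{curl}w$ is the curl of a $2\pi\mathbb Z$-valued edge field supported in $B_r$. Adding this field and changing $\sigma$ defines a bijection $\mathsf T_s$ from the flat configurations of chirality $\alpha$ onto those with label $s$. It preserves the $V$-fibers and their measures, and it adds to $y$ a fixed field $y_s$ supported in $B_{2r}$.

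Let $y_s^*=y_s+D\psi_s$ minimize $\mathcal Q_\sigma$ among all $\psi_s$ supported in $V$. We compose $\mathsf T_s$ with the shift of $\phi$ by $\varphi(\psi_s-\bar\psi_s)$, where $\varphi$ is a cut-off between $B_{3r}$ and $B_{4r}$. By Lemma 3.2 a), the new $y_s$ is supported in $B_{5r}$ and satisfies $|y_s|\le C|y_s^*|$.

**Step 2:** Proof of a). We have $\hat F_\alpha(h)=\mathbb E\tilde F(h+\psi)$, where $\psi$ is the Dirichlet field of $V$ and
$$\tilde F(\phi)=F(\mathsf T_s\phi)\exp\big(\tfrac12\mathcal Q_\alpha(D\phi)-\tfrac12\mathcal Q_\sigma(D\phi+y_s)\big).$$
This function depends only on $\phi$ in $B_{6r}$. Let $\mathsf h=D(\varphi'h)$, with $\varphi'$ a cut-off between $B_{6r}$ and $B_{7r}$. Then $|\mathsf h|\le C[h]$, and the Cameron–Martin formula gives
$$\hat F_\alpha(h)=\mathbb E\big[\tilde F(\psi)\,e^{\mathcal Q_\alpha(D\psi,\mathsf h)-\mathcal Q_\alpha(\mathsf h,\mathsf h)/2}\big].$$
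We use this formula also for complex $h$. It then suffices to estimate, for real $\mathsf h$,
$$\mathbb E\big[|\tilde F(\psi)|e^{\mathcal Q_\alpha(D\psi,\mathsf h)}\big]=\frac{\mathcal Z_\sigma(V)}{\mathcal Z_\alpha(V)}\,e^{-\frac12\mathcal Q_\sigma(y_s^*)+\mathcal Q_\alpha(y_s^*-y_s,\mathsf h)}\ \mathbb E\big[|F|\,e^{\mathcal Q_\alpha(D\psi_\sigma,\mathsf h)}\big].\tag{5.2}$$
On the right, $F$ is evaluated at the configuration with $y=y_s^*+D\psi_\sigma$. By (5.1), the logarithm of the last expectation is at most
$$\log\mathfrak s_{B_r}(F)-\tau|s|+\mathbb E\sup_z\Big[\frac\vartheta2|y_s^*+z+D\psi_\sigma-\zeta^\sigma|_{B_r}^2+\mathcal Q_\alpha(z,\mathsf h)-\frac12\mathcal Q_\sigma(z)\Big].$$
Here $z$ ranges over $D\mathbb R^V$, so it is $\mathcal Q_\sigma$-orthogonal to $y_s^*$. For large $g$, the first term in the bracket is thus at most
$$\tfrac{1+\vartheta}4\big(\mathcal Q_\sigma(y_s^*)+\mathcal Q_\sigma(z)\big)+C|D\psi_\sigma-\zeta^\sigma|^2_{B_r}.$$
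By Lemma 3.3, (5.2) is bounded by $\mathfrak s_{B_r}(F)\exp\big(C(1+|s|)-\tau|s|-c|y_s^*|^2+C|\mathsf h|^2\big)$. We choose $\tau\ge C$.

**Step 3:** Proof of b). On $\Lambda$, the configurations with a given label split into orbits under the shifts of $\phi$. The orbits are indexed by the two winding numbers $j\in\mathbb Z^2$. The computation of Step 2 with $\mathsf h=0$ bounds the integral over an orbit by $C\mathcal Z_\alpha(\Lambda)\mathfrak s_\Lambda(F)e^{-c|y_j^*|^2}$, up to a normalization common to all orbits.

Constant fields are orthogonal to the range of $D$, so $|y_j^*-y_{j'}^*|\ge c|j-j'|$. The sum over $j$ is therefore bounded. Finally, some flat orbit has $|y^*|^2\le Cg$, which gives $\int\chi_\Lambda d\gamma\ge e^{-Cg}\mathcal Z_\alpha(\Lambda)$ in the same normalization. ∎

An insertion has *charge* $m$ if adding a constant $\theta'$ to all angles multiplies it by $e^{im\theta'}$. For $m\in\{0,\pm1\}$ and $\mathfrak z\in\mathbb C^\Sigma$ we put
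$$\mathcal V_{\mathfrak z}=\mathfrak z_{\sigma_0}\,e^{im\theta(x_0)}\chi_0,\qquad\Delta=m^2\eta/2 .$$
The next result says that, from far away, an insertion looks like a polynomial or like some $\mathcal V_{\mathfrak z}$.

**Proposition 5.2.** *There are linear maps $\operatorname{Loc}$ and $\operatorname{loc}$, independent of $n$, with the following properties.*

*i) If $F$ is real, $\mathcal G$-invariant and of charge $0$, then $\operatorname{Loc}F\in\mathcal P$ and*
$$|\operatorname{Loc}F|_r\le C\|F\|_{B_r},\qquad\|F-\operatorname{Loc}F\|_{B_{Lr}}\le CL^{-3}\|F\|_{B_r}.$$
*Moreover, $\operatorname{Loc}P=P$ and $\|P\|_{B_{Lr}}\le C|P|_{Lr}$.*

*ii) If $F$ has charge $m$, then $\operatorname{loc}F\in\mathbb C^\Sigma$ and*
$$|\operatorname{loc}F|\le C(Lr)^\Delta\|F\|_{B_r},\qquad\|F-\mathcal V_{\operatorname{loc}F}\|_{B_{Lr}}\le CL^{-1}\|F\|_{B_r}.$$
*Moreover, $\operatorname{loc}\mathcal V_{\mathfrak z}=\mathfrak z$ and $\|\mathcal V_{\mathfrak z}\|_{B_{Lr}}\le C(Lr)^{-\Delta}|\mathfrak z|$.*

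*Proof.* Write $\Phi(h)=(1+N(h))^3e^{CN(h)^2/L^2}$ and $\|F\|=\|F\|_{B_r}$.

**Step 1:** A replacement principle. Let $F'$ have finite norm and be supported on flat configurations. We claim that
$$|\hat F_\alpha-\hat F_\alpha'|\le\mathsf m\,\Phi\ \text{ for all }\alpha\quad\Longrightarrow\quad\|F-F'\|_B\le C\mathsf m+L^{-3}\|F\|.\tag{5.3}$$
After subtracting a null insertion, we split $F$ according to whether the total vorticity vanishes.

If it does not, then on $B\setminus B_r$ the field $y-\zeta^\sigma$ comes from an edge field with circulation at least $2\pi\sqrt g$ in modulus. The Cauchy–Schwarz inequality on concentric squares gives $|y-\zeta^\sigma|^2_{B\setminus B_r}\ge cg\log L$. This part thus gains a factor $L^{-cg}\le L^{-3}$.

By Step 1 of Lemma 5.1, the rest of $F-F'$ vanishes on fibers without flat configurations. Hence it differs by a null insertion from $(\hat F_{\sigma_0}-\hat F'_{\sigma_0})(h)\chi_B$. Let $h^\alpha$ be the harmonic extension of a potential of $\zeta^\alpha$. Lemma 3.2 b) and the Sobolev inequality give
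$$N(h)\le N(h^\alpha)+C|y-\zeta^\alpha|_B,\qquad\mathbb EN(h^\alpha)^2\le C .$$
For large $L$ this implies $|||\Phi\chi_B|||_B\le C$, and (5.3) follows.

**Step 2:** Proof of ii). Define $\mathfrak z=\operatorname{loc}F$ by requiring $\hat{\mathcal V}_{\mathfrak z}(0)=\hat F(0)$ for every $\alpha$. We have
$$\hat F(h)=e^{imh(x_0)/\sqrt g}\hat F(h-h(x_0)),\qquad\hat{\mathcal V}_{\mathfrak z}(h)=e^{imh(x_0)/\sqrt g}\hat{\mathcal V}_{\mathfrak z}(0).$$
Lemma 3.2 c) gives $|\hat{\mathcal V}_{\mathfrak z}(0)|\asymp|\mathfrak z_\alpha|(Lr)^{-\Delta}$. Lemma 5.1 and Cauchy's estimate give $|\hat F-\hat{\mathcal V}_{\mathfrak z}|\le CL^{-1}\|F\|\Phi$. All the claims now follow from (5.3).

**Step 3:** Proof of i). Take $x_0=0$ and write $h_v(x)=v\cdot x/\ell$. The Dirichlet field of a larger square is the independent sum of that of $V$ and a harmonic field. Lemma 3.2 b) and c) therefore give
$$\hat P_\alpha(h)=\ell^{-2}\sum_{x\in B_0}P_\alpha\big(\ell a_x(\nabla h)\big)+\operatorname{tr}(P_\alpha^2\mathcal D_\alpha),\qquad|\mathcal D_\alpha|\le C(Lr)^{-2},$$
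with $\mathcal D_\alpha$ independent of $P$ and $h$. By (5.3), $\|P\|_B\le C|P|_{Lr}$.

Let $\operatorname{Loc}F$ be the unique $P$ for which $\hat P_\alpha(h_v)$ is the second-order Taylor polynomial of $v\mapsto\hat F_\alpha(h_v)$. Since $[h_v]\le Cr|v|$, Cauchy's estimate gives $|\operatorname{Loc}F|_r\le C\|F\|$.

Now let $h$ be harmonic with $h(0)=0$. Put $v=\ell a_0(\nabla h)$ and write $h=h_v+h_2+h_3$, where $h_2$ is the even part of $h$. All three functions are harmonic,. Taylor's formula gives
$$[h_v]\le CN(h)/L,\qquad[h_2]\le CN(h)/L^2,\qquad[h_3]\le CN(h)/L^3 .$$
The symmetry $\theta(x)\mapsto-\theta(-x)$ fixes every chirality, so the linear part of $\hat F_\alpha$ vanishes on $h_2$. Expanding to second order and using Cauchy's estimates, we find $|\hat F_\alpha(h)-\hat P_\alpha(h_v)|\le CL^{-3}\|F\|\Phi$.

The explicit formula for $\hat P_\alpha$ gives the same bound for $\hat P_\alpha(h)-\hat P_\alpha(h_v)$, because $\sum_{B_0}a_x(\nabla h_2)=0$. We conclude by (5.3). ∎

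## 6. Proof of the convergence of the flow

Put $r_k=2L^k$ and $\varepsilon_k=2^{-k}\varepsilon$. We consider the levels $k$ with $10r_k\le n$. Two blocks are *$k$-adjacent* if their distance is at most $3r_k$. This defines *$k$-connected* sets and *$k$-components*. An insertion attached to a set $Y$ at level $k$ is measured in $\|\cdot\|_{Y^{r_k}}$. For distinct $k$-components these neighborhoods are disjoint.

An *observable* is a bounded function $O$ of $(\theta,\sigma)$ on a finite set $\mathcal M_0$ of blocks. We equip it with *marks* $\mathcal M_0\supset\mathcal M_1\supset\cdots$ such that $\mathcal M_k\subset\mathcal M_{k+1}^{r_k}$. The marks eventually reduce to one block, in which we choose a base site $x_0$. For the partition function we use $\mathcal M_k=\emptyset$.

Given $Y\supset\mathcal M_k$, choose uniformly a set $Y'$ of minimal cardinality with
$$\mathcal M_k\subset Y'\subset Y\subset(Y')^{3r_k},$$
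and then delete $\mathcal M_k\setminus\mathcal M_{k+1}$ from it. Let $\pi_k(Y,U)$ be the probability of the outcome $U$. This thinning acts independently on the $k$-components. It sends each of them to a nonempty $(k+1)$-connected set, and $Y\subset U^{4r_k}$.

An isolated unmarked block is kept. In every other component at most half of the unmarked blocks are kept. Indeed, color a spanning forest by the parity of the depth, with roots at the marks if there are any. Either color class, together with the marks, is a competitor for $Y'$.

We define
$$K_0(Y)=f_Y,\qquad J_0(Y)=O\sum_{Y':\,Y'\cup\mathcal M_0=Y}K_0(Y'),\qquad K_{k+1}(U)=\sum_Y\pi_k(Y,U)K_k(Y),$$
and we obtain $J_{k+1}$ from $J_k$ in the same way, using the marks. Then, as insertions on $\Lambda$,
$$\rho_\Lambda=\sum_YK_k(Y),\qquad O\rho_\Lambda=\sum_{Y\supset\mathcal M_k}J_k(Y).\tag{6.1}$$

Preimages of distinct $(k+1)$-components are not $k$-adjacent. By induction, $K_k(Y)$ is therefore the product of its values on the $k$-components of $Y$. Likewise $J_k(Y)=J_k(Y^*)K_k(Y\setminus Y^*)$, where $Y^*$ is the union of the components that meet $\mathcal M_k$. The insertion $K_k(0):=K_k(\{0\})$ is real, $\mathcal G$-invariant, of charge $0$, and independent of $n$.

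We measure these quantities by
$$\mathcal N_k=L^{2k}\sum_{Y\ni0,\ k\text{-connected}}\varepsilon_k^{1-\#Y}\|K_k(Y)\|,\qquad\mathcal R_k=\sum_{Y=Y^*\ne\mathcal M_k}\varepsilon_k^{-\#(Y\setminus\mathcal M_k)}\|J_k(Y)\| .$$
We write $\mathcal N_k'$ for the part of $\mathcal N_k$ with $\#Y\ge2$, and we abbreviate $\mathsf J_k=J_k(\mathcal M_k)$. Proposition 4.4 and the exponential bound on the number of connected sets give $\mathcal N_0'\le C\varepsilon^3$ and $\mathcal R_0\le C_{\#\mathcal M_0}\varepsilon\sup|O|$.

**Lemma 6.1.** *If $\varepsilon$ is small in terms of $L$ and $\mathcal N_k\le\varepsilon_k^2$, then*
$$L^{2k+2}\|K_{k+1}(0)-K_k(0)\|+\mathcal N'_{k+1}\le C_L\varepsilon_k^3,\tag{6.2}$$
$$\|\mathsf J_{k+1}-\mathsf J_k\|+\mathcal R_{k+1}\le C_{L,\#\mathcal M_k}\,\varepsilon_k\,(\|\mathsf J_k\|+\mathcal R_k).\tag{6.3}$$
*The norms on the left are taken at level $k+1$.*

*Proof.* A *piece* is a $k$-connected set $Y$ together with an outcome $U$. Its weight is $\pi_k(Y,U)\|K_k(Y)\|\varepsilon_{k+1}^{-\#U}$. Let $\mathsf q$ be the sum of the weights, multiplied by $e^{\#U}$, over the pieces with $0\in U$.

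For $\#Y\ge2$ we have $\#U\le\#Y/2$, so these pieces contribute at most $C\varepsilon_k^2L^{-2k}$ to $\mathsf q$. Adding the single block gives $\mathsf q\le C\varepsilon_kL^{-2k}$. Hence $\mathsf q':=\mathsf q\,\#B_{3r_{k+1}}\le CL^2\varepsilon_k\le1$.

Consider the families of pieces whose outcomes are linked to a given set $X$ by $(k+1)$-adjacency. Their total weight is at most $e^{\mathsf q'\#X}$. This follows, as in [15], by induction on the number of generations: the descendants of a piece contribute at most $e^{\#U}$, and the sum over the first generation is bounded by an exponential. Nonempty families thus contribute at most $\mathsf q'e^{\#X}$.

We now use (4.1). In (6.2), single pieces with $\#Y\ge2$ contribute at most $L^{2k+2}\varepsilon_{k+1}\cdot C\varepsilon_k^2L^{-2k}$. Families of two or more pieces contribute at most $L^{2k+2}\varepsilon_{k+1}\mathsf q\mathsf q'$. Both quantities are at most $C_L\varepsilon_k^3$.

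For (6.3), let $j=\#(Y^*\setminus\mathcal M_k)$. If $j=0$, the attached family of pieces must be nonempty, which gives the factor $\mathsf q'e^{\#\mathcal M_k}$. If $j\ge1$, the corresponding term of $\mathcal R_k$ is multiplied by at most
$$\varepsilon_k^j\,(e/\varepsilon_{k+1})^{\lfloor j/2\rfloor}e^{\#\mathcal M_k}\le2e\,\varepsilon_k\,e^{\#\mathcal M_k}.\qquad∎$$

We can now choose the pitch and the stiffness of the reference measure.

**Proposition 6.2.** *Let $L$ be a sufficiently large absolute constant. For all large $g$ there is $t$ with $|t|_1\le\varepsilon^2$ such that $\mathcal N_k\le\varepsilon_k^2$ at every level, on every torus with $n\ge n_0$.*

*Proof.* Let $P_k(t)=\operatorname{Loc}K_k(0)$, computed with $r=r_k$ on a large torus, and put $P_{-1}=t$.

**Step 1:** Continuity. For a fixed real $v$, parametrize the fiber of $h_v$ by $\theta|_V$, by $\sigma$, and by the integers $(w-\nabla\theta)/2\pi$. The indicator functions in $K_k(0)$ then do not depend on $t$. The rest of the integrand is continuous in $t$ and dominated by a Gaussian function of the integers. Hence $\widehat{K_k(0)}(h_v)$ is continuous in $t$.

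By Lemma 5.1 and Montel's theorem, its Taylor coefficients in $v$ are continuous as well. So is $\mathcal D_\alpha$, and therefore so is $P_k(t)$.

**Step 2:** Increments. Put $F_k=K_k(0)-P_{k-1}$, so that $P_k-P_{k-1}=\operatorname{Loc}F_k$. Suppose that $k=0$ or $\mathcal N_{k-1}\le\varepsilon_{k-1}^2$. For $\varepsilon$ small in terms of $L$ we then have
$$L^{2k}\|F_k\|\le CL^{-1}\varepsilon_k^2,\qquad r_k^2|P_k-P_{k-1}|_{r_k}\le C_1L^{-1}\varepsilon_k^2.\tag{6.4}$$
For $k=0$ this follows from Propositions 4.4 and 5.2. For $k\ge1$ we write
$$F_k=\big(K_k(0)-K_{k-1}(0)\big)+\big(K_{k-1}(0)-P_{k-1}\big)$$
and use (6.2) and Proposition 5.2 i).

**Step 3:** A fixed point. Let $e_k(t)$ be the radial retraction of $P_k-P_{k-1}$ onto the ball in (6.4). The norms $r^2|\cdot|_r$ increase with $r$. For large $L$, the continuous map $t\mapsto-\sum_{k\ge0}e_k(t)$ therefore sends $\{|t|_1\le\varepsilon^2\}$ into itself. Let $t$ be a fixed point, given by Brouwer's theorem.

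Assume inductively that $\mathcal N_j\le\varepsilon_j^2$ for $j<k$, on all the tori considered. By (6.4), $e_j=P_j-P_{j-1}$ for $j<k$. Hence $P_{k-1}=-\sum_{j\ge k}e_j$, and $r_k^2|P_{k-1}|_{r_k}\le CL^{-1}\varepsilon_k^2$. It follows that
$$\mathcal N_k\le L^{2k}\big(\|P_{k-1}\|+\|F_k\|\big)+\mathcal N_k'\le CL^{-1}\varepsilon_k^2+C_L\varepsilon_k^3\le\varepsilon_k^2.\qquad∎$$

We fix these $L$ and $t$, and we put $\kappa=\log2/\log L$. From now on absolute constants may depend on $L$.

**Proposition 6.3.** *To every marked observable $O$ of charge $m\in\{0,\pm1\}$ one can associate $\mathfrak z(O)\in\mathbb C^\Sigma$, invariant under block translations, with the following properties.*

*i) If $m=0$, then $\mu_n(O)=\frac1{\#\Sigma}\sum_\alpha\mathfrak z_\alpha(O)+O(n^{-\kappa})$.*

*ii) We have $\mathfrak z_\alpha(u_{x_0})=1+O(\varepsilon)$ and $\mathfrak z_\alpha(\mathbf 1_{\{\sigma_0=\alpha'\}})=\mathbf 1_{\{\alpha=\alpha'\}}+O(\varepsilon)$, with absolute constants.*

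*iii) Let $O_1,\dots,O_l$ be block translates of fixed observables, with base sites $x_j$ and charges $m_j\in\{0,\pm1\}$ adding up to zero. Let $\mathsf d=\min_{i\ne j}|x_i-x_j|$ be large. With suitable marks for the product,*
$$\mathfrak z_\alpha\Big(\prod_jO_j\Big)=\prod_j\mathfrak z_\alpha(O_j)e^{im_jp_\alpha\cdot x_j}\prod_{i<j}e^{m_im_j\mathfrak a_\alpha(x_i-x_j)/g}+O\big(\mathsf d^{-\kappa-\eta\sum_jm_j^2/2}\big).$$

*The constants in i) and iii) may depend on $T$, $\delta$ and the fixed observables.*

*Proof.* **Step 1:** Construction of $\mathfrak z$. Start at a level $k_0$ at which only one mark is left, and choose any $\mathfrak z_{k_0-1}$. Put
$$\mathfrak z_k=\operatorname{loc}\mathsf J_k,\qquad\mathsf u_k=L^{k\Delta}\big(\|\mathsf J_k-\mathcal V_{\mathfrak z_{k-1}}\|+\mathcal R_k\big).$$
Apply Proposition 5.2 ii) to $\mathsf J_k-\mathcal V_{\mathfrak z_{k-1}}$, and use (6.3). Since $\Delta\le\frac12$ and $L$ is large, we get
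$$|\mathfrak z_k-\mathfrak z_{k-1}|\le C_2\mathsf u_k,\qquad\mathsf u_{k+1}\le\tfrac13\mathsf u_k+C\varepsilon_k|\mathfrak z_{k-1}|.$$
Thus $|\mathfrak z_{k-1}|+2C_2\mathsf u_k$ grows at most by a factor $1+C\varepsilon_k$ per step, and it stays bounded. Consequently $\mathsf u_k=O(2^{-k})$, the vectors $\mathfrak z_k$ converge to some $\mathfrak z(O)$, and
$$\|\mathsf J_k-\mathcal V_{\mathfrak z(O)}\|+\mathcal R_k\le C_O\,2^{-k}L^{-k\Delta}.\tag{6.5}$$
For the observables in ii) we have $k_0=0$ and $\mathsf J_0=O\chi_0+Of_0$. Choosing $\mathcal V_{\mathfrak z_{-1}}=O\chi_0$ gives $\mathsf u_0\le C\varepsilon$. This proves ii).

**Step 2:** Proof of i). At the last level $k$ we have $n\le CL^k$, so $\sum_{Y\ne\emptyset}\|K_k(Y)\|_\Lambda\le e^{C\varepsilon_k^2}-1$. By (6.1) and (6.5),
$$\|\rho_\Lambda-\chi_\Lambda\|_\Lambda+\|O\rho_\Lambda-\mathcal V_{\mathfrak z(O)}\|_\Lambda\le C_O2^{-k}.$$
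By symmetry, the chiralities contribute equally to $\int\chi_\Lambda d\gamma$. Lemma 5.1 b) now gives i).

**Step 3:** Proof of iii). For the product we use the union of the marks until $r_k$ exceeds its diameter, and afterwards only the mark of $O_1$. Let $k_1$ be the last level at which the marks of different factors are not adjacent, so that $\ell r_{k_1}\asymp\mathsf d$. Put $\Delta'=\eta\sum_jm_j^2/2$.

For $k\le k_1$, the insertion $\mathsf J_k$ is the product of the corresponding insertions of the factors. Hence $\|\mathsf J_k\|=O(L^{-k\Delta'})$. Since $\varepsilon_k\to0$, (6.3) gives $\mathcal R_k=O(2^{-k}L^{-k\Delta'})$ for these $k$. After level $k_1$, the quantity $\|\mathsf J_k\|+\mathcal R_k$ grows at most by a factor $1+C_l\varepsilon_k$ per step. By (6.3) and (6.5), for all $k\ge k_1$,
$$\Big\|\mathsf J_k-\prod_j\mathcal V_{\mathfrak z(O_j)}\Big\|=O\big(2^{-k_1}L^{-k_1\Delta'}\big),$$
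where the $j$-th factor is placed at $x_j$.

We apply $\operatorname{loc}$, which is bounded on insertions of charge $0$. The product is mapped to
$$\prod_j\mathfrak z_\alpha(O_j)e^{im_jp_\alpha\cdot x_j}\ \mathbb E\,e^{i\sum_jm_j\psi(x_j)/\sqrt g}.$$
Letting $k\to\infty$ and using Lemma 3.2 c) proves iii). ∎

## 7. Proof of the main result

We use three classical facts about smooth, finite-range, rotation-invariant interactions on $\mathbb Z^2$.

1. Every Gibbs measure is invariant under global spin rotations [9].
2. The ergodic components of a periodic Gibbs measure are Gibbs measures [12, Chapter 14].
3. Every periodic Gibbs measure defines a tangent functional to the pressure [12, Chapter 16].

*Proof of Theorem 2.1.* **Step 1:** The pure phases. Under $\rho_\Lambda d\gamma$, each $\sigma_b$ is almost surely a local function of $\theta$. By rotation invariance and Proposition 6.3 i), the measures $\mu_n$ converge on bounded local functions. The limit $\mu$ is a translation-invariant Gibbs measure.

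For a real observable $O$ of charge $0$, let $\overline O$ be the almost sure limit of the averages of its block translates. In a product of such averages, all but a vanishing fraction of the terms are well separated. Proposition 6.3 i) and iii) give
$$\mu(O\,\overline O_1\cdots\overline O_l)=\frac1{\#\Sigma}\sum_\alpha\mathfrak z_\alpha(O)\prod_j\mathfrak z_\alpha(O_j).\tag{7.1}$$
Bounded random vectors are determined by their moments. Hence $(\overline O_j)_j$ has the law of $(\mathfrak z_\alpha(O_j))_j$ with $\alpha$ uniform in $\Sigma$.

By Proposition 6.3 ii), the averages of the indicators $\mathbf 1_{\{\sigma_0=\alpha'\}}$ distinguish the values of $\alpha$. They therefore define a partition into $\ell\mathbb Z^2$-invariant events of equal probability. Let $\mu_\alpha$ be the corresponding conditional measures. By (7.1), for any choice of the marks,
$$\mu_\alpha(O)=\mathfrak z_\alpha(O),\qquad\overline O=\mathfrak z_\alpha(O)\quad\mu_\alpha\text{-a.s.}$$

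The ergodic components of $\mu_\alpha$ are Gibbs measures, hence rotation-invariant. They agree with $\mu_\alpha$ on observables of charge $0$. Thus $\mu_\alpha$ is itself an $\ell\mathbb Z^2$-ergodic Gibbs measure. The group $(\mathbb Z/\ell\mathbb Z)^2$ permutes these at most four measures. Since $\ell$ is coprime to $6$, it acts trivially, and each $\mu_\alpha$ is translation-invariant.

**Step 2:** The correlation. Put $\mathfrak Z(x)=\mathfrak z_\alpha(u_x)$, with base site $x$. This function is $\ell\mathbb Z^2$-periodic and equals $1+O(\varepsilon)$. Proposition 6.3 iii) gives
$$\mu_\alpha(u_x\bar u_{x'})=\mathfrak Z(x)\overline{\mathfrak Z(x')}\,e^{ip_\alpha\cdot(x-x')}e^{-\mathfrak a_\alpha(x-x')/g}+O(|x-x'|^{-\eta-\kappa}).$$
By translation invariance, $\mathfrak Z(x)\overline{\mathfrak Z(x')}$ depends only on $x-x'$. Therefore $\mathfrak Z/\mathfrak Z(0)$ is a character of $\mathbb Z^2$. It is uniformly close to $1$, so it is trivial. Lemma 3.2 c), together with the form of $p_\alpha$ and $A_\alpha$, now yields the formulas in i) and ii). The amplitude is independent of $\alpha$ by symmetry.

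**Step 3:** There are no other states. Let $O$ be a real, continuous, $\mathcal G$-invariant function of $\theta$ on $B_j$, $j\ge1$, of charge $0$. Denote its block translates by $O_b$. We multiply the Gibbs weight by $\prod_be^{\varsigma O_b}$ and replace $K_0$ by
$$K_0^\varsigma(Y)=\sum_{Y_1\cup Y_2^j=Y}f_{Y_1}\,\chi_{Y\setminus Y_1}\prod_{b\in Y_2}\big(e^{\varsigma O_b}-1\big).$$
Assume that $|e^{\varsigma O}-1|\le\varepsilon^{2\#B_j}$. Then $K_0^\varsigma(0)=f_0$, and $|||K_0^\varsigma(Y)|||_{Y^2}\le(C\varepsilon^2)^{\#Y}$ with an absolute constant. The factorization, the symmetries and the continuity in $t$ are preserved. Section 6 used nothing else about $K_0$, so it applies, with $t$ depending on $\varsigma$.

By Proposition 6.3 i), the expectations of $O$ in the perturbed measures converge as $n\to\infty$, uniformly for small $\varsigma$. They are the derivatives in $\varsigma$ of the finite-volume pressures. Hence the limiting pressure is differentiable at $\varsigma=0$, with derivative $\mu(O)$.

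It follows that $\mu'(O)=\mu(O)$ for every translation-invariant Gibbs measure $\mu'$. Since $\mu'$ is rotation-invariant, its average over $\mathcal G$ equals $\mu$. Thus $\mu'$ has a translation-invariant density with respect to $\mu$, and it is a convex combination of the ergodic measures $\mu_\alpha$.

**Step 4:** Asymptotics. By Lemma 3.1, $\Sigma$ is a single point if $\Theta\le-K$ and has four elements if $\Theta\ge K$. In the limit described in iii) we have $\delta_*\to0$ and $|t|_1\le g^{-1/12}\to0$. In the first case $g\sim4|\Theta|$. In the second case $g\sim8\Theta$, $q\sim\sqrt{2T\Theta}$, and $\ell q\ge c$. Inserting these relations in (3.2) proves iii). ∎

## 8. Appendix

*Proof of Lemma 3.2.* On $[-\pi,\pi]^2$ we have $\widehat{\mathcal L}(\mathbf k)\asymp|\mathbf k|^2(1+\ell|\mathbf k|)^2$ and $\widehat{\mathcal L}(\mathbf k)=\mathbf k\cdot A_\alpha\mathbf k+O(\ell^2|\mathbf k|^4)$. Each derivative of the symbols below costs at most a factor $C/|\mathbf k|$. Also $|\nabla\phi|\le C|D\phi|$, because $\xi\ge c$.

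a) By the product rule, the difference at a site is bounded by $C\mathsf s^{-1}|\phi-\bar\phi|+C|\nabla\phi|$. We conclude by the Poincaré inequality on $S$.

b) A dyadic decomposition of $1/\widehat{\mathcal L}$ gives $|\nabla^j\mathfrak a_\alpha(x)|\le C_j|x|^{-j}$ for $j\ge1$. Let $\tilde h=\varphi(h-\bar h)$, where $\varphi$ is supported in $S$ and equals $1$ on the concentric square of side $5\mathsf s/6$. Then $\mathcal L\tilde h$ is supported near the region where $\varphi$ varies. Let $\varphi'$ be a cut-off on the scale $\mathsf s$ that equals $1$ on this support and vanishes within distance $c\mathsf s$ of the inner square. For $x$ in the inner square,
$$|\nabla^jh(x)|=|\nabla^j\mathfrak a_\alpha*\mathcal L\tilde h(x)|\le C\,\big|D\big(\varphi'\nabla^j\mathfrak a_\alpha(x-\cdot)\big)\big|\,|D\tilde h|\le C_j\mathsf s^{-j}|Dh|_S .$$
The statement about random $h$ follows because $\nabla^jh(x)$ is a linear functional of $Dh|_S$.

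c) Let $\varphi$ be a fixed bump function equal to $1$ near the origin. The difference $1/\widehat{\mathcal L}(\mathbf k)-\varphi(\ell\mathbf k)/(\mathbf k\cdot A_\alpha\mathbf k)$ is $O(\ell^2(1+\ell|\mathbf k|)^{-4})$. Its integral is $O(1)$, and the integral of the modulus of its gradient is $O(\ell)$. It therefore contributes a bounded constant plus $O(\ell/|x|)$ to $\mathfrak a_\alpha(x)$. The subtracted term gives the logarithmic kernel mollified on the scale $\ell$. This proves the expansion, with a bounded constant.

The Green function of $B_r$ with pole $x_0$ is $h-\mathfrak a_\alpha(\cdot-x_0)$, where $h$ is the harmonic extension of $\mathfrak a_\alpha(\cdot-x_0)$. Cutting off $\mathfrak a_\alpha(\cdot-x_0)-g\eta\log r$ in the inner half of the square produces a bounded function with bounded energy. Its harmonic extension is $h-g\eta\log r$. The Poincaré inequality and b) then give $h(x_0)=g\eta\log r+O(1)$.

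Finally, the variance of $\sum m_j\psi(x_j)$ is the supremum of $2\sum m_j\phi(x_j)-\mathcal Q_\alpha(D\phi)$ over functions $\phi$ supported in $B_r$. It increases to $(2\pi)^{-2}\int|\sum m_je^{i\mathbf k\cdot x_j}|^2/\widehat{\mathcal L}$, which is the stated limit.

d) The symbols of the covariances are $O(T_*\ell^2(1+\ell|\mathbf k|)^{-2})$. The region $|\mathbf k|\le1/\ell$ contributes $O(T_*)$. Each dyadic shell $|\mathbf k|\asymp\nu\ge1/\ell$ contributes at most $CT_*\min\{1,(\nu|x-x'|)^{-1}\}$. Summing over the shells proves the claim. ∎
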